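\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{{\mathbb R}}
\def\Sc{{\mathcal S}}
\def\RR{{\mathcal R}}
\def\M{{\mathcal M}}
\def\A{{\mathcal A}}
\def\U{{\mathcal U}}
\def\PP{{\mathcal P}}
\def\BMO{{\rm BMO}}
\def\CMO{{\rm CMO}}
\def\rec{{\rm rec}}
\def\ec{{\rm ec}}
\def\rdist{{\rm rdist}}

\title[Compactness of bi-commutators]{A characterization of compactness for bi-commutators, and its limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the symbols $b$ in product $\BMO$ for which the iterated commutator $[[b,H_1],H_2]$ is compact on $L^p(\R^2)$, $1<p<\infty$. The criterion is a vanishing Carleson condition on the wavelet coefficients of $b$, tested on Cauchy integrals of sets. We also prove that for general symbols no condition on the size of the coefficients can characterize compactness or boundedness, because bi-commutators contain uniformly complemented copies of all matrix spaces.
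\end{abstract}

\maketitle

\section{Introduction}

The commutator $[b,H]$ with the Hilbert transform is bounded exactly when $b\in\BMO$, and compact exactly when $b\in\CMO$ \cite{Neh,Har,Uchi}. Both conditions involve only the size of the wavelet coefficients of $b$. Villarroya \cite{Vil} proved a $T(1)$ theorem in which $\CMO$ governs the compactness of general Calder\'on-Zygmund operators. In two parameters, the basic example is the bi-commutator $C_b=[[b,H_1],H_2]$, or equivalently the little Hankel operator on the bidisc. Its norm lies between the rectangular and the product $\BMO$ norms of $b$ \cite{FS}. Ferguson and Lacey \cite{FL} stated that it is comparable to the latter, and Lacey, Terwilleger and Wick \cite{LTW} deduced a compactness criterion from this. The proof in \cite{FL} has a gap, however; see Holmes, Treil and Volberg \cite{HTV}. There are results for the family of all dyadic martingale transforms \cite{BP}, for off-diagonal exponents \cite{AHLMO,MOi} and for Schatten classes \cite{BaP,LW}. They do not decide when $C_b$ is compact on $L^p$, even for bounded $b$.

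In this paper we answer that question for every $b$ in product $\BMO$. The product version of $\CMO$ compares a sum of squared wavelet coefficients over a family of rectangles with the area of their union. We show that $C_b$ is compact if and only if the same condition holds in each frequency quadrant with the area replaced by a holomorphic capacity. Equivalently, the coefficients form a vanishing Carleson measure for the holomorphic Hardy space, and it is enough to test this on Cauchy integrals of indicator functions.

The hypothesis $b\in\BMO$ cannot be removed, and no other size condition would allow us to remove it. Our second theorem embeds the $N\times N$ matrices into the bi-commutators, with constants independent of $N$ and with different entries carried by different wavelets. Consequently there are two symbols whose wavelet coefficients have the same moduli, such that one bi-commutator is compact on every $L^p$ and the other is bounded on none. No change of basis helps: the space of symbols is not isomorphic to a complemented subspace of any Banach lattice.

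Section 2 contains the definitions and the two main results, Theorems \ref{main} and \ref{matrices}. In Section 3 we prove the necessity of a rectangular condition. In Section 4 we reduce the wavelet matrix of the operator to a paraproduct plus its transpose. In Section 5 we separate these two terms and prove Theorem \ref{main}. Section 6 proves Theorem \ref{matrices}, and is independent of Sections 3--5.

Two points in the proofs deserve attention. As stressed in \cite{HTV}, the difficulty with lower bounds is that $C_b$ is a sum of paraproducts which might cancel. We find that the mixed ones are controlled by the \emph{rectangular} norm up to a logarithm (Lemma \ref{mixed}), and that the remaining two can be separated by a stopping time (Proposition \ref{separation}). The second point is that this logarithm leaves room for a mixed paraproduct to dominate all other terms, and this is how arbitrary matrices appear. That an isolated mixed paraproduct is sensitive to signs was shown by Martikainen and Orponen \cite{MOr}. Our construction uses a variant of Carleson's counterexample \cite{Car,Tao}, with independent variables simulated by lacunary frequencies as in \cite{Bou}. The form of our criterion is modelled on the theorem of Arcozzi, Rochberg, Sawyer and Wick on the Dirichlet space \cite{ARSW}.

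\section{Definitions and statement of the main results}

\subsection{Bi-commutators and Hankel forms}
The spectrum of a function is the support of its Fourier transform $\int f(x)e^{-ix\cdot\xi}dx$. Let $\Sc_0$ be the space of Schwartz functions on $\R^2$ with compact spectrum disjoint from the axes, and $\Sc_+$ the subspace of those with spectrum in $(0,\infty)^2$. A \emph{symbol} is a distribution acting on $\Sc_0$. For $\sigma\in\{\pm1\}^2$, let $P_\sigma$ be the Fourier projection onto the corresponding quadrant. We put $P=P_{(1,1)}$ and $H^p=PL^p$, and extend functions in $H^p$ holomorphically to the product of upper half-planes.

The bi-commutator and the Hankel form of a symbol $b$ are
$$
C_b=-4\sum_\sigma\sigma_1\sigma_2P_\sigma bP_{-\sigma},
\qquad
\Gamma_b(f,g)=\langle fg,b\rangle\quad(f,g\in\Sc_+).
$$
Thus $C_b$ is bounded or compact on $L^2$ if and only if the Hankel forms of the four reflections $b(\sigma_1x,\sigma_2y)$ are so on $H^2$. We recall that an operator compact on $L^{p_0}$ and bounded on $L^{p_1}$ is compact for all intermediate exponents \cite{Kra}. Since $C_b$ is its own transpose, its boundedness or compactness on $L^p$ implies the same on $L^{p'}$ and on $L^2$.

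\subsection{Wavelets and Carleson sequences}
Let $\RR$ be the family of dyadic rectangles $R=I\times J$. Let $\RR_M$ be the finite subfamily of those contained in $[-2^M,2^M]^2$ with both sides at least $2^{-M}$. With $c(I)$ the centre of $I$, we write, essentially as in \cite{Vil}, $w_I(x)=1+|x-c(I)|/|I|$ and
$$
\ec(I,I')=\frac{\min(|I|,|I'|)}{\max(|I|,|I'|)},\qquad
\rdist(I,I')=1+\frac{|c(I)-c(I')|}{\max(|I|,|I'|)}.
$$
We set $z_I=c(I)+i|I|$ and $z_R=(z_I,z_J)$. Averages are denoted by $\langle F\rangle_R$ and $\ell^2$ norms by $\|c\|$. We write $\M$ for the Hardy-Littlewood maximal operator on $\R$ and for the strong maximal operator on $\R^2$. Then $|f(z_R)|\lesssim\inf_R\M f$ for $f\in H^p$.

For a Schwartz function $\varphi$ on $\R$ with mean zero, let $\varphi_I(x)=|I|^{-1/2}\varphi((x-\inf I)/|I|)$ and $[\varphi]=\sup(1+|x|)^{10}(|\varphi|+|\varphi'|)$. Then $\|\sum c_I\varphi_I\|_2\lesssim[\varphi]\|c\|$.

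Let $\psi$ be the positive frequency part of the Meyer wavelet \cite{Mey}. It is a Schwartz function with spectrum in $[2\pi/3,8\pi/3]$. The functions $\psi_R=\psi_I\otimes\psi_J$ are the image under $P$ of an orthonormal wavelet basis. So they form a Parseval frame of $H^2$, and
\begin{equation}\label{LP}
\Big\|\sum c_R\psi_R\Big\|_p\lesssim\|Sc\|_p,\qquad Sc=\Big(\sum|c_R|^2\frac{1_R}{|R|}\Big)^{1/2},\quad 1<p<\infty.
\end{equation}
We write $b_R=\langle b,\psi_R\rangle$.

\begin{definition}
For a sequence $\beta=(\beta_R)$, let $\|\beta\|_*^2$ be the supremum of $|\Omega|^{-1}\sum_{R\subset\Omega}|\beta_R|^2$ over all sets $\Omega$ of finite positive measure. Let $\|\beta\|_\rec^2$ be the same supremum over dyadic rectangles $\Omega$.
\end{definition}

Integration over level sets gives, for functions $F\ge0$ on $\R^2$ and on $\R$ respectively,
\begin{gather}
\sum_R|\beta_R|^2\inf_RF\le\|\beta\|_*^2\int F,\label{emb}\\
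\sum_{I\subset I_0}\sum_J|\beta_{I\times J}|^2\inf_JF\le\|\beta\|_\rec^2|I_0|\int F.\label{embrec}
\end{gather}
From now on $\BMO$ is the product space of Chang and Fefferman \cite{CF}. It contains $L^\infty$, and its norm is equivalent to the norm $\|\cdot\|_*$ of the Meyer coefficients. We shall use that $\|(b_R)\|_*\lesssim\|b\|_\BMO$ and that $\|C_b\|_{p\to p}\lesssim\|b\|_\BMO$ for $1<p<\infty$. The latter is the inclusion $H^p\cdot H^{p'}\subset H^1$ together with duality.

\subsection{The holomorphic Carleson condition}
\begin{definition}
For a symbol $b$ and a finite non-empty family $\U\subset\RR$, let
\begin{gather*}
\|b\|_{\mathcal C}^2=\sup\Big\{\sum_R|b_R|^2|f(z_R)|^2: f\in H^2,\ \|f\|_2\le1\Big\},\\
{\rm cap}(\U)=\inf\big\{\|f\|_2^2: f\in H^2,\ |f(z_R)|\ge1\text{ for all }R\in\U\big\}.
\end{gather*}
\end{definition}

The number $\|b\|_{\mathcal C}$ is the norm on $\ell^2(\RR)$ of the paraproduct
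$$
(\Pi c)_R=\overline{b_R}\sum_{R'}c_{R'}\psi_{R'}(z_R).
$$
By \eqref{emb}, $\|\Pi\|\lesssim\|b\|_\BMO$.

\subsection{Main results}

\begin{theorem}\label{main}
For $b\in\BMO$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma_b$ is compact on $H^2$.
\item[(ii)] $\displaystyle\lim_{M\to\infty}\ \sup_{0<|\Omega|<\infty}\frac1{|\Omega|}\sum_{R\notin\RR_M}|b_R|^2|P1_\Omega(z_R)|^2=0$.
\item[(iii)] $\displaystyle\lim_{M\to\infty}\ \sup_{\U}\frac1{{\rm cap}(\U)}\sum_{R\in\U\setminus\RR_M}|b_R|^2=0$.
\item[(iv)] $H^2$ embeds compactly into $L^2(\mu_b)$, where $\mu_b=\sum_R|b_R|^2\delta_{z_R}$.
\end{enumerate}
For each $1<p<\infty$, the operator $C_b$ is compact on $L^p(\R^2)$ if and only if the four reflections of $b$ satisfy these conditions. Moreover, if $\|b\|_\BMO\le1$, then
\begin{equation}\label{quant}
\|\Gamma_b\|\lesssim\|b\|_{\mathcal C}\log^{\frac12}\Big(e+\frac1{\|b\|_{\mathcal C}}\Big),\qquad
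\|b\|_{\mathcal C}\lesssim\|\Gamma_b\|\log^{\frac52}\Big(e+\frac1{\|\Gamma_b\|}\Big).
\end{equation}
\end{theorem}

The norm of a matrix will always be its operator norm on $\ell^2$.

\begin{theorem}\label{matrices}
There are functions $b^N_{ij}\in\Sc_+$, $1\le i,j\le N<\infty$, such that $\sum\|b_{ij}^N\|_2<\infty$, each $\psi_R$ is orthogonal to all but at most one of them, and the following holds. Let $A^N$ be $N\times N$ matrices with uniformly bounded entries, and let $b=\sum A^N_{ij}b^N_{ij}$. Then, for every $1<p<\infty$,
$$
\|C_b\|_{p\to p}\approx_p\sup_N\|A^N\|,
$$
and $C_b$ is compact on $L^p(\R^2)$ if and only if $\|A^N\|\to0$.
\end{theorem}

\begin{corollary}\label{nogo}
{\rm (a)} There are $b,\tilde b\in H^2$ with $|b_R|=|\tilde b_R|$ for all $R$, such that $C_b$ is compact and $C_{\tilde b}$ is unbounded on $L^p$ for every $1<p<\infty$.

{\rm (b)} Let $1<p<\infty$. The space of symbols with $C_b$ compact on $L^p$, normed by $\|C_b\|_{p\to p}$, is not isomorphic to a complemented subspace of a Banach lattice. Neither is the space of symbols with $C_b$ bounded on $L^p$.
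\end{corollary}

\begin{remark}
Part (a) rules out, as criteria for general symbols, product $\BMO$ and $\CMO$, their rectangular versions, and every Carleson or capacitary condition on $\mu_b$. In particular, the logarithms in \eqref{quant} cannot both be removed. We do not claim that the exponent $5/2$ is optimal.
\end{remark}

\section{Necessity of the rectangular condition}

The first inequality below goes back to \cite{FS}. We include a proof because we need its compact version.

\begin{lemma}\label{rect}
We have $\|(b_R)\|_\rec\lesssim\|\Gamma_b\|$ and $\|(b_R)\|_\rec\lesssim\|\Pi\|$. If $\Gamma_b$ or $\Pi$ is compact, then
\begin{equation}\label{recvan}
\lim_{M\to\infty}\|(b_R)_{R\notin\RR_M}\|_\rec=0.
\end{equation}
\end{lemma}

\begin{proof}
For $Q=I_0\times J_0\in\RR$, let
$$
k_Q(x,y)=\Big(1-i\frac{x-c(I_0)}{|I_0|}\Big)^{-1}\Big(1-i\frac{y-c(J_0)}{|J_0|}\Big)^{-1}.
$$
Then $k_Q\in H^2$, $\|k_Q\|_2^2\approx|Q|$, and $|k_Q(z_R)|\gtrsim1$ for $R\subset Q$. This proves the statements about $\Pi$.

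Now let $d$ be a unit vector with finite support in $\{R\subset Q\}$, and let $g=k_Q^{-1}\sum d_R\psi_R\in\Sc_+$. Then $\sum d_R\overline{b_R}=\Gamma_b(k_Q,g)$. For $I\subset I_0$, the function $|I_0|^{-1}(x-c(I_0))\psi_I$ is a combination of $\psi_I$ and $(x\psi)_I$ with bounded coefficients. Hence $g=\sum_{\nu=1}^4T_\nu d^\nu$, where the $T_\nu:\ell^2\to H^2$ are fixed bounded operators and $|d^\nu_R|\lesssim|d_R|$. This gives the inequality. If $\Gamma_b$ is compact, so are the forms $\Gamma_b(\cdot,T_\nu\,\cdot)$. Their restrictions to sequences supported off $\RR_M$ then tend to zero in norm, which gives \eqref{recvan}.
\end{proof}

\section{The operator acting on wavelets}

Since $(\psi_R)$ is a Parseval frame, the matrix
$$
\Gamma(c,d)=\Gamma_b\Big(\sum c_R\psi_R,\sum d_R\psi_R\Big)
$$
has the same norm as $\Gamma_b$, and is compact exactly when $\Gamma_b$ is. In this section we compare it with $\Pi+\Pi^T$. The sequences $c,d$ are always finitely supported. In one variable, put
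$$
\theta_Ic=\sum_{|I'|>|I|}c_{I'}\psi_{I'},\qquad
\bar\theta_Ic=\sum_{|I'|\ge|I|}c_{I'}\psi_{I'},\qquad
e_Ic=\sum_{I'}c_{I'}\psi_{I'}(z_I).
$$

\begin{lemma}\label{one}
{\rm (a)} For each $c=(c_I)$ there is a function $c^*$ with $\|c^*\|_2\lesssim\|c\|$ such that $|e_Ic|\le\inf_Ic^*$ and $|\theta_Ic|+|\bar\theta_Ic|\le w_I\inf_Ic^*$ for all $I$.

{\rm (b)} For $c=(c_R)$, let $\Phi_R=(\theta_I\otimes\theta_J-e_I\otimes e_J)c$. Then $|\Phi_R(x,y)|\le\gamma_Rw_I(x)^3w_J(y)^3$, where the numbers $\gamma_R$ satisfy
$$
\sum_R|\beta_R|^2\gamma_R^2\lesssim\|\beta\|_\rec^2\|c\|^2\quad\text{for every sequence }\beta.
$$
\end{lemma}

\begin{proof}
(a) Let $f_j=\sum_{|I|=2^{-j}}c_I\psi_I$ and $f=\sum f_j$. By the location of the spectra, $\theta_Ic$ and $\bar\theta_Ic$ are convolutions of a Schwartz kernel of scale $|I|$ with $f$ minus boundedly many $f_j$. Such a convolution with a function $h$ is $O(w_I\inf_I\M h)$. So we can take $c^*=C\M f+C(\sum(\M f_j)^2)^{1/2}$.

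(b) The coefficient of $c_{I'}$ in $\theta_Ic(x)-e_Ic$ is bounded by a constant times
$$
|I|^{-1/2}w_I(x)^3a_{I,I'},\qquad a_{I,I'}=\ec(I,I')^{3/2}\rdist(I,I')^{-2}.
$$
For $|I'|>|I|$ this is the mean value inequality on the segment from $x$ to $z_I$. For $|I'|\le|I|$ it follows from $|\psi(x+it)|\lesssim e^{-t}(1+|x|)^{-2}$. The matrix $(a_{I,I'})$ is bounded on $\ell^2$ by Schur's test. Therefore the functions $F_I=\sum_{I'}a_{I,I'}(c_{I'\times\cdot})^*$ satisfy $\sum\|F_I\|_2^2\lesssim\|c\|^2$, and
$$
|((\theta_I-e_I)\otimes\theta_J)c|\lesssim w_I^3w_J|I|^{-1/2}\inf_JF_I.
$$
The term $(e_I\otimes(\theta_J-e_J))c$ is symmetric. We conclude by \eqref{embrec}.
\end{proof}

The next lemma controls the mixed paraproducts.

\begin{lemma}\label{mixed}
Let $\beta_R\ge0$, $\|\beta\|_*\lesssim1$ and $\|\beta\|_\rec\le\rho$. Let $F_I,G_J\ge0$ be functions on $\R$ with $\sum\|F_I\|_2^2\le1$ and $\sum\|G_J\|_2^2\le1$. Then
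$$
\sum_{R=I\times J}\beta_R\,\inf_JF_I\,\inf_IG_J\lesssim\rho\log^{1/2}(e+1/\rho).
$$
\end{lemma}

\begin{proof}
We may assume that only finitely many $F_I,G_J$ are non-zero. Put $u_R=|I|^{-1/2}\inf_JF_I$ and $v_R=|J|^{-1/2}\inf_IG_J$, so that the sum is $\sum\beta_R|R|^{1/2}u_Rv_R$. We ignore its zero terms. Define $F,G\ge0$ and $D_R$ by
\begin{gather*}
F(x,y)^2=\sum_I\frac{1_I(x)}{|I|}F_I(y)^2,\qquad G(x,y)^2=\sum_J\frac{1_J(y)}{|J|}G_J(x)^2,\\
D_{I\times J}=\sum_{J'\supseteq J}v_{I\times J'}^2.
\end{gather*}
Then $\|F\|_2,\|G\|_2\le1$ and $D_R\le G^2$ on $R$. By \eqref{embrec} with the variables interchanged,
\begin{equation}\label{D1}
\sum_R\beta_R^2D_R=\sum_{J'}\frac1{|J'|}\sum_{J\subseteq J'}\sum_I\beta_{I\times J}^2\inf_IG_{J'}^2\le\rho^2.
\end{equation}
For fixed $I$ and $y$, the numbers $D_{I\times J}$ with $J\ni y$ are the partial sums of the $v_{I\times J}^2$. Since $u_{I\times J}^2\le F_I(y)^2/|I|$, it follows that for all $\lambda>0$
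\begin{equation}\label{D2}
\sum_{R:\,D_R\le\lambda}u_R^2v_R^21_R\le\lambda F^2.
\end{equation}

Let $\delta=\min(\rho^2,1)$. Call $R$ \emph{low} if $D_R\le\delta G^2$ on a subset $E_R\subset R$ with $|E_R|\ge|R|/2$. Otherwise call $R$ \emph{high}; then $\delta G^2<D_R\le G^2$ on half of $R$. At each point we apply \eqref{D2} with $O(\log(e/\delta))$ dyadic values of $\lambda$, and obtain
$$
\sum_{\rm high}|R|\frac{u_R^2v_R^2}{D_R}\le2\int\sum_{R:\,\delta G^2<D_R\le G^2}\frac{u_R^2v_R^2}{D_R}1_R\lesssim\log\frac e\delta.
$$
By \eqref{D1} and Cauchy-Schwarz, the high rectangles obey the stated bound.

Now let $Z^2=\sum_{\rm low}u_R^2v_R^21_{E_R}$. By \eqref{D2} we have $Z\le\delta^{1/2}FG$, so $\|Z\|_1\le\rho$. Put a low rectangle in class $m$ if $m$ is the largest integer with $|R\cap\{Z>2^m\}|>|R|/4$. The union $\Omega_m$ of class $m$ has measure $O(|\{Z>2^m\}|)$, by the strong maximal theorem. Each of its members satisfies $|E_R\cap\{Z\le2^{m+1}\}|\ge|R|/4$. Therefore
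$$
\sum_{{\rm class}\ m}\beta_R^2\lesssim|\Omega_m|,\qquad\sum_{{\rm class}\ m}|R|u_R^2v_R^2\lesssim4^m|\Omega_m|.
$$
So the low rectangles contribute at most $C\sum2^m|\Omega_m|\lesssim\|Z\|_1\le\rho$.
\end{proof}

\begin{proposition}\label{decomp}
Let $\|b\|_\BMO\le1$ and $\rho=\|(b_R)\|_\rec$. Then
$$
\|\Gamma-\Pi-\Pi^T\|\lesssim\rho\log^{1/2}(e+1/\rho).
$$
If \eqref{recvan} holds, then $\Gamma-\Pi-\Pi^T$ is compact.
\end{proposition}

\begin{proof}
Write $R'\sim R$ if $\ec(I,I'),\ec(J,J')\ge1/8$, and let
$$
\beta_R^2=\sum_{R'\sim R}|b_{R'}|^2\,\rdist(I,I')^{-4}\rdist(J,J')^{-4}.
$$
Consider the pairs whose two relative distances are about $2^m$ and $2^n$. Each $R'$ occurs in $O(2^{m+n})$ of them, and $R\subset\Omega$ implies $R'\subset\{\M1_\Omega\gtrsim2^{-m-n}\}$. This set has measure $O(4^{m+n}|\Omega|)$. When $\Omega$ is a rectangle, all these $R'$ lie in four dyadic rectangles of measure $O(2^{m+n}|\Omega|)$. Hence $\|\beta\|_*\lesssim1$ and $\|\beta\|_\rec\lesssim\rho$. Property \eqref{recvan} also passes to $\beta$, since finitely many $b_{R'}$ contribute a square summable sequence living on finitely many scales.

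Suppose that $\Phi$ has spectrum in $[0,\frac{8\pi}{3|I|}]\times[0,\frac{8\pi}{3|J|}]$ and $|\Phi|\le w_I^3w_J^3$. The frame expansion of $\Phi\psi_R$ involves only $R'\sim R$, with rapidly decaying coefficients. So
\begin{equation}\label{bump}
|\langle\Phi\psi_R,b\rangle|\lesssim\beta_R.
\end{equation}

We group the pairs of rectangles in $\Gamma(c,d)$ by comparing their sides. The pairs in which the rectangle of $c$ is strictly longer in both directions give
$$
\sum_Rd_R\langle\psi_R\,(\theta_I\otimes\theta_J)c,b\rangle=\sum_Rd_R(\Pi c)_R+\sum_Rd_R\langle\Phi_R\psi_R,b\rangle.
$$
The last sum is $O(\rho\|c\|\|d\|)$ by \eqref{bump} and Lemma \ref{one}(b). The reversed pairs give $\Pi^T$ in the same way. The pairs in which the rectangle of $c$ is not longer in $x$ and not shorter in $y$ give
$$
\sum_R\big\langle\psi_R\;\bar\theta_I(d_{\cdot\times J})\otimes\bar\theta_J(c_{I\times\cdot}),b\big\rangle.
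$$
This has the stated bound by \eqref{bump}, Lemma \ref{one}(a) and Lemma \ref{mixed}, with $F_I=(c_{I\times\cdot})^*$ and $G_J=(d_{\cdot\times J})^*$. What is left is the transpose of this form, minus the same form with $\bar\theta-\theta$ in place of $\bar\theta$. Both obey the same estimate.

Each error term is a sum over $R$, and for fixed $R$ the summand is a Hilbert-Schmidt form, since $\sum_{|I'|\ge|I|}|I'|^{-1}\rdist(I,I')^{-2}<\infty$. The sum over $R\notin\RR_M$ satisfies the above bounds with $\rho$ replaced by $\|(\beta_R)_{R\notin\RR_M}\|_\rec$. This proves compactness under \eqref{recvan}.
\end{proof}

\section{$L^p$ compactness}

We now show that $\Pi$ and $\Pi^T$ cannot cancel. To do so we replace $\Pi$ by a matrix that is exactly triangular. For a Schwartz function $\varphi$ with mean zero, let
$$
\ell_I^\varphi c=\sum_{|I'|>|I|}c_{I'}\langle\varphi_{I'}\rangle_I,\qquad
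(\Pi^\varphi c)_R=\overline{b_R}\,(\ell_I^\varphi\otimes\ell_J^\varphi)c.
$$

\begin{lemma}\label{averages}
For two such functions $\varphi,\tilde\varphi$ and any $c=(c_R)$, there is $F\ge0$ with $\|F\|_2\lesssim[\varphi][\tilde\varphi]\|c\|$ and $|(\ell_I^\varphi\otimes\ell_J^{\tilde\varphi})c|\le\langle F\rangle_R$ for all $R$.
\end{lemma}

\begin{proof}
In one variable, $\ell_I^\varphi c=\langle Tc\rangle_I-|I|^{-1/2}(Bc)_I$, where $Tc=\sum c_I\varphi_I$ and $B_{I,I'}=1_{|I'|\le|I|}|I|^{-1/2}\int_I\varphi_{I'}$. If $x_0,x_1$ are the endpoints of $I$, the mean zero of $\varphi$ gives
$$
|B_{I,I'}|\lesssim[\varphi]\,\ec(I,I')^{1/2}\big(w_{I'}(x_0)^{-2}+w_{I'}(x_1)^{-2}\big).
$$
Schur's test for each fixed eccentricity shows that $\|B\|\lesssim[\varphi]$. Let $T'c=\sum(Bc)_Ih_I$, where the $h_I$ are the Haar functions. Then $\ell^\varphi_Ic=\langle Tc-|I|^{1/2}h_IT'c\rangle_I$, and $T,T':\ell^2\to L^2$ have norm $O([\varphi])$. We take for $F$ the sum of the moduli of the four resulting tensor products applied to $c$.
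\end{proof}

For $\A\subset\RR$, a subscript $\A$ denotes compression to $\ell^2(\A)$.

\begin{proposition}\label{separation}
Let $\|b\|_\BMO\le1$, $\A\subset\RR$ and $\epsilon>0$. If
$$
\|(b_R)_{R\in\A}\|_\rec\le\epsilon\quad\text{and}\quad\|\Pi_\A+\Pi_\A^T\|\le\epsilon,
$$
then $\|\Pi_\A\|\lesssim\epsilon\log^2(e+1/\epsilon)$.
\end{proposition}

\begin{proof}
We may assume that $\epsilon<1/2$.

{\bf 1)} Let $K=16/\epsilon$. Choose a smooth $\varphi$ with mean zero, supported in $[-K/8,K/8]$, with $[\psi-\varphi]\lesssim\epsilon$. Since $(\Pi^\psi c-\Pi c)_R=\overline{b_R}\langle\Phi_R\rangle_R$, Lemma \ref{one}(b) gives $\|\Pi^\psi_\A-\Pi_\A\|\lesssim\epsilon$. Lemma \ref{averages} and \eqref{emb} give $\|\Pi^\psi-\Pi^\varphi\|\lesssim\epsilon$. Thus $T=\Pi_\A^\varphi$ satisfies
$$
\|T\|\lesssim1,\qquad\|T-\Pi_\A\|\lesssim\epsilon,\qquad\|T+T^T\|\lesssim\epsilon.
$$
Write $R\prec R'$ if both sides of $R$ are strictly shorter than those of $R'$ and the concentric dilates satisfy $KR\subset KR'$. This is a strict partial order. By the support of $\varphi$, the number $\ell_Rc=(\ell_I^\varphi\otimes\ell_J^\varphi)c$ involves only those $c_{R'}$ with $R'\succ R$.

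{\bf 2)} Let $c\in\ell^2(\A)$ be finitely supported on rectangles contained in a set $\Omega$, with $\|c\|_*\le1$. We claim that
\begin{equation}\label{atom}
\|\Pi_\A c\|\lesssim\epsilon\log(1/\epsilon)|\Omega|^{1/2}.
\end{equation}
It suffices to prove this for $Tc$. Let $\delta=\epsilon K^{-2}$ and $n=\lceil K^8\epsilon^{-4}\rceil$. Define
\begin{align*}
U_0&=\{R: R\preceq R'\text{ for some }R'\text{ with }c_{R'}\ne0\},\\
U_{i+1}&=\{R: R\preceq R'\text{ for some }R'\text{ with }|\ell_{R'}(c1_{U_i})|>\delta\}.
\end{align*}
These families decrease, and each is closed downwards under $\prec$. The sequence $Tc$ is supported in $U_0$. The union of the rectangles of $U_0$ lies in $\{\M1_\Omega\ge K^{-2}\}$, so it has measure $O(K^4|\Omega|)$. Let $L_i=U_i\setminus U_{i+1}$ for $i<n$, let $L_n=U_n$, and put $c_i=c1_{L_i}$.

The block $1_{L_i}T1_{L_j}$ vanishes for $i<j$. So the part of $T$ with $i>j$ is the corresponding triangular part of $T+T^T$. Triangular truncation on $n+1$ blocks has norm $O(\log n)$ \cite{KP}. Hence this part of $T$ has norm $O(\epsilon\log(1/\epsilon))$, and it remains to estimate the diagonal blocks.

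Let $i<n$ and $R\in L_i$. No $R'\succ R$ belongs to $U_{i+1}$, so $|\ell_Rc_i|=|\ell_R(c1_{U_i})|\le\delta$. Therefore
$$
\sum_{i<n}\|1_{L_i}Tc_i\|^2\le\delta^2\sum_{R\in U_0}|b_R|^2\lesssim\delta^2K^4|\Omega|=\epsilon^2|\Omega|.
$$
For the last block, let $F_i$ be the function that Lemma \ref{averages} associates with $c_i$. Given $R\in U_n$ and $i<n$, choose a maximal $R'\succeq R$ with $|\ell_{R'}(c1_{U_i})|>\delta$. No $R''\succ R'$ belongs to $U_{i+1}$, so $\delta<|\ell_{R'}c_i|\le\langle F_i\rangle_{R'}$. Since $R\subset KR'$, we get $\M F_i\ge\delta K^{-2}$ on $R$. The union $\Omega'$ of the rectangles of $U_n$ thus satisfies
$$
n\delta^2K^{-4}|\Omega'|\le\sum_{i<n}\|\M F_i\|_2^2\lesssim\|c\|^2\le|\Omega|.
$$
Hence $\|Tc_n\|^2\lesssim\|c_n\|^2\le|\Omega'|\lesssim\epsilon^2|\Omega|$. This proves \eqref{atom}.

{\bf 3)} Let $c,d$ be finitely supported unit vectors in $\ell^2(\A)$, and let $Z=Sc+Sd$. Put a rectangle of their supports in class $m$ if $m$ is the largest integer with $|R\cap\{Z>2^m\}|>|R|/2$. Let $c^m,d^m$ be the restrictions to class $m$, let $\Omega_m$ be the union of that class, and let $t_m=4^m|\Omega_m|$. Then $\sum t_m\lesssim1$. Since $Z\le2^{m+1}$ on half of each rectangle of class $m$, we also have $\|c^m\|_*+\|d^m\|_*\lesssim2^m$.

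By \eqref{emb}, $\int(Sc^m)^2G\lesssim4^m\int_{\Omega_m}\M G$ for $G\ge0$. So $\|Sc^m\|_p\lesssim2^m|\Omega_m|^{1/p}$ for $p=4$, and also for $p=4/3$ by H\"older's inequality. Let $f^m=\sum c^m_R\psi_R$. We apply \eqref{emb} to the weights $|b_Rd_R^k|$ and use \eqref{LP}:
\begin{align*}
\Big|\sum_Rd_R^k(\Pi c^m)_R\Big|&\lesssim2^k\int_{\Omega_k}\M f^m\lesssim2^{k+m}|\Omega_m|^{1/p}|\Omega_k|^{1/p'}\\
&=2^{(m-k)(1-2/p)}t_m^{1/p}t_k^{1/p'}.
\end{align*}
With the better of the two exponents, this is $O(2^{-|m-k|/2}(t_m+t_k))$. So the pairs with $|m-k|>2\log_2(1/\epsilon)$ contribute $O(\epsilon)$ in total. By \eqref{atom}, each remaining pair contributes $O(\epsilon\log(1/\epsilon)(t_mt_k)^{1/2})$. Summing these completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\|b\|_\BMO\le1$. Condition (iv) says that $\Pi$ is compact. Under either (i) or (iv), Lemma \ref{rect} and Proposition \ref{decomp} show that $\Gamma-\Pi-\Pi^T$ is compact. So (iv) implies (i). If (i) holds, then $\Pi+\Pi^T$ is compact, and Proposition \ref{separation} applies to $\A=\RR\setminus\RR_M$ with $\epsilon\to0$ as $M\to\infty$. Since $\Pi-\Pi_\A$ has finite rank, (iv) follows. The same three results, with $\A=\RR$, give \eqref{quant}.

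Let $\mu_M$ be the part of $\mu_b$ with $R\notin\RR_M$, and let $Vf=(Pf(z_R))_R$. By \eqref{emb}, $V$ is bounded from $L^q$ to $L^q(\mu_M)$ for $1<q<\infty$, uniformly in $M$. Condition (iv) means that its norm for $q=2$ tends to zero, and this implies (ii) and (iii). Conversely, (ii) and (iii) each imply that $V$ is of restricted weak type $(2,2)$ with a constant tending to zero. For (iii) this holds because ${\rm cap}(\U)\le\lambda^{-2}\|f\|_2^2$ when $|Vf|>\lambda$ on $\U$. By the Marcinkiewicz theorem \cite[Ch.~V]{SW}, the norms for $q=3/2$ and $q=3$ tend to zero. The Riesz-Thorin theorem then gives (iv).

Finally, $C_b$ is bounded on every $L^p$. So it is compact on $L^p$ if and only if it is compact on $L^2$, that is, if and only if the four reflections satisfy (i).
\end{proof}

\section{Matrices as bi-commutators}

Theorem \ref{matrices} will follow by assembling the finite blocks given by the next result.

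\begin{proposition}\label{block}
For each $N$ there are functions $b_{ij}\in\Sc_+$ and orthonormal systems $(f_i)$, $(g_j)$ in $\Sc_+$, $1\le i,j\le N$, such that $b_A=\sum A_{ij}b_{ij}$ satisfies
$$
\Gamma_{b_A}(f_i,g_j)=\overline{A_{ij}},\qquad\|C_{b_A}\|_{p\to p}\lesssim_p\|A\|\quad(1<p<\infty),
$$
with constants independent of $N$. Points in the spectra of two different $b_{ij}$ differ in some coordinate by a factor larger than $4$.
\end{proposition}

\subsection{The construction}
Let $L,h_0,K$ be large integers, to be chosen in this order. Put $h_t=2^th_0$ and $n=h_L$. Let $\phi$ be a real $2\pi$-periodic trigonometric polynomial with $0\le\phi\le1$, such that the means $m_2$ of $\phi^2$ and $m_4$ of $\phi^4$ satisfy
$$
m_2\le1/2,\qquad(2m_4)^{2n}\ge1/2.
$$
A high Fej\'er mean of the indicator of a half period will do. Let $q\ge100(\deg\phi+8^{2N})$ be a power of two, and let $Q=q^{K+2}$. Implicit constants will not depend on any of these parameters.

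Take the binary tree of depth $n$. We denote the depth of a vertex by $|v|$, and call $n-|v|$ its height. The leaves $k,l,\dots$ are ordered from left to right. Below each leaf $k$ we attach one more vertex $k'$. We enumerate all the vertices in two ways, starting with $0$ at the root. In both enumerations a vertex precedes its descendants. In $s_1$ each left subtree precedes the corresponding right subtree, and in $s_2$ the right one comes first. For $1\le|v|\le n$ and $1\le i\le2N$, put
\begin{gather*}
r_v=\phi\big(Q^{s_1(v)}x-Q^{s_2(v)}y\big),\qquad W_v=\prod_ur_u,\\
\zeta_{k,i}=\exp\Big(\sqrt{-1}\,8^i\big(Q^{s_1(k')}x+Q^{s_2(k')}y\big)\Big).
\end{gather*}
The product runs over the path from the root to $v$, root excluded, and $W=1$ at the root. The minus sign in $r_v$ is what makes Lemma \ref{tree} below true.

For leaves $k<l$, let $h(k,l)$ be the height of their last common ancestor. We say that the pair has \emph{level} $t\in\{1,\dots,L\}$ if $h_{t-1}<h(k,l)\le h_t$, and then set $\omega_{kl}=1/(Lh_t)$. For the other pairs, $\omega_{kl}=0$. The periodic version of our symbol is
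$$
B_A=\sum_{k<l}B_{kl},\qquad B_{kl}=\omega_{kl}W_kW_l\sum_{i,j=1}^NA_{ij}\,\zeta_{l,i}\,\zeta_{k,N+j}.
$$
Note that $\|B_A\|_\infty\le4^nN^2\|A\|$. We shall prove that for $f\in H^p$ and $g\in H^{p'}$ of norm one,
\begin{equation}\label{upper}
\Big|\int fg\overline{B_A}\Big|\lesssim_p\|A\|\Big(1+N^2\big(L^{-\eta}+2^Lh_0^{-\eta}+4^nK^{-\eta}\big)\Big).
\end{equation}
Here and below, $\eta>0$ depends only on $p$. We use freely the Littlewood-Paley inequality $\|(\sum|P_\alpha f|^2)^{1/2}\|_p\lesssim_p\|f\|_p$ for Fourier projections onto disjoint unions of dyadic frequency blocks \cite[Ch.~IV]{St}.

\subsection{Frequency gaps}
The sets $G_\kappa=\bigcup_{s\ge0}(Q^sq^\kappa,Q^sq^{\kappa+1})$, $1\le\kappa\le K$, are disjoint. By the Littlewood-Paley inequality, the $L^p$ norms of the parts of $f$ with $\xi_1\in G_\kappa$ are bounded in $\ell^{\max(p,2)}$ as a sequence in $\kappa$. The same holds for $\xi_2$, and for $g$ with $p'$. So for some $\kappa$ these four parts all have norm $O(K^{-\eta})$. Discarding them accounts for the last term in \eqref{upper}.

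We fix this $\kappa$ and put $\tau_s=Q^sq^\kappa$, so that $q^2\tau_{s-1}\le Q^s\le\tau_s/q$. From now on $f$ and $g$ are \emph{gapped}: in each variable their spectrum lies in the union of the intervals $Z_0=[0,\tau_0]$ and $Z_s=[q\tau_{s-1},\tau_s]$, $s\ge1$. For $\nu=1,2$ we define three Fourier projections in the variable $\xi_\nu$:
$$
D_v^\nu\text{ onto }Z_{s_\nu(v)},\qquad E_v^\nu\text{ onto }[0,\tau_{s_\nu(v)}],\qquad\Delta_v^\nu=\sum_{u\text{ strictly below }v}D_u^\nu.
$$
We write $E_v=E_v^1E_v^2$. A product of factors $r_v^2$ over distinct vertices with $s_\nu(v)\le s$ has spectrum in $|\xi_\nu|\le\tau_s/10$. If instead all $s_\nu(v)>s$, then its non-zero frequencies have $|\xi_\nu|\ge Q^{s+1}/2$. This gives two rules.

\begin{enumerate}
\item[(R1)] If $F\in L^1$ has spectrum in $|\xi_\nu|\le4\tau_s$, and $s_\nu(v)>s$ for all $v$ in a set $V$, then $\int F\prod_{v\in V}r_v^2=m_2^{\#V}\int F$.
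\item[(R2)] If $f$ is gapped, then $E_v^\nu f$ and the functions $D_u^\nu f$ with $s_\nu(u)>s_\nu(v)$ are mutually orthogonal for the weight $W_v^2$.
\end{enumerate}

\subsection{Two embedding lemmas}

\begin{lemma}\label{tree}
For gapped $f\in H^2$ and $0\le j\le n$,
$$
\sum_{|v|=j}\|W_vE_vf\|_2^2\lesssim\|f\|_2^2.
$$
\end{lemma}

\begin{proof}
Call the sum $T_j$, and put
$$
X_j=\sum_{|v|=j}\|W_v\Delta_v^1E_v^2f\|_2^2,\qquad Y_j=\sum_{|v|=j}\|W_vE_v^1\Delta_v^2f\|_2^2.
$$
Throughout, $u$ is a child of $v$ and $|u|\le n$. We split
$$
E_u^1\Delta_u^2f=E_v^1\Delta_u^2f+(E_u^1-E_v^1)\Delta_u^2f.
$$
By (R1) in $x$ and (R2) in $y$, the sum of $\|W_uE_v^1\Delta_u^2f\|_2^2$ over the two children is at most $\frac12\|W_vE_v^1\Delta_v^2f\|_2^2$. The projections $(E_u^1-E_v^1)\Delta_u^2$ are mutually orthogonal as $u$ runs over the tree: through the second factor for unrelated vertices, and through the first for a vertex and its descendant. Hence
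$$
Y_{j+1}^{1/2}\le2^{-1/2}Y_j^{1/2}+\epsilon_j,\qquad\sum\epsilon_j^2\le\|f\|_2^2.
$$
It follows that $\sum Y_j\lesssim\|f\|_2^2$. Likewise $\sum X_j\lesssim\|f\|_2^2$.

Next write $E_uf=g_u+\delta_u$, where $g_u=(E_u^1-D_u^1)(E_u^2-D_u^2)f$. Then $\sum_u\|\delta_u\|_2^2\le2\|f\|_2^2$. On the spectrum of $W_v^2\delta_u\overline{g_u}$ we have $\xi_1>-Q^{s_1(u)}$ and $\xi_2>-Q^{s_2(u)}$, and at least one coordinate is positive. The frequencies of $r_u^2$ are integer multiples of $(Q^{s_1(u)},-Q^{s_2(u)})$, and none of them lies in that region. So $g_u$ and $\delta_u$ are orthogonal for the weight $W_u^2$, and (R1) gives
$$
\|W_uE_uf\|_2^2\le\tfrac12\|W_vg_u\|_2^2+\|\delta_u\|_2^2.
$$
If $u$ is the left child and $\tilde u$ the right one, then $g_u=E_vf+E_v^1(D^2_{\tilde u}+\Delta^2_{\tilde u})f$. By (R2),
$$
\|W_vg_u\|_2^2\le\|W_vE_vf\|_2^2+\|W_vE_v^1\Delta_v^2f\|_2^2.
$$
The right child is symmetric. Therefore $T_{j+1}\le T_j+X_j+Y_j+\sum_{|u|=j+1}\|\delta_u\|_2^2$, and we sum in $j$.
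\end{proof}

Fix a smooth $\chi$ equal to $1$ on $[-2,2]$ and supported in $[-4,4]$. Let $\tilde E_v^\nu$ be the multiplier $\chi(\xi_\nu/\tau_{s_\nu(v)})$. It agrees with $E_v^\nu$ on gapped functions.

\begin{lemma}\label{oneparam}
Let $(u_\alpha)$ be vertices of height $h\ge1$, with repetitions allowed. For $1<p<\infty$ and $\nu=1,2$,
$$
\Big\|\Big(\sum_\alpha\sum_{l\text{ below }u_\alpha}|W_l\tilde E_l^\nu F_\alpha|^2\Big)^{1/2}\Big\|_p\lesssim_ph^{1/2}\Big\|\Big(\sum_\alpha|F_\alpha|^2\Big)^{1/2}\Big\|_p.
$$
The same holds with $\tilde E_{l'}^\nu$ in place of $\tilde E_l^\nu$.
\end{lemma}

\begin{proof}
Take $\nu=1$ and fix $y$. Let $\lambda_l$ be $\tau_{s_1(l)}$ or $\tau_{s_1(l')}$, according to the case. We claim that for a vertex $u$ of height $h$ and any interval $I$,
$$
\sum_{l\text{ below }u,\ \lambda_l|I|\ge1}\int_IW_l^2\,dx\lesssim h|I|.
$$
Let $l_0$ be the first leaf in the sum. Every other leaf is at or below one of the at most $h$ vertices $v$ that branch off to the right from the path between $u$ and $l_0$. Majorize $1_I$ by a function with spectrum in $[-1/|I|,1/|I|]$ and integral $O(|I|)$, and drop from $W_l$ the factors strictly above $v$. If $v$ has height $j$, the one variable form of (R1) shows that each of its $2^j$ leaves contributes $O(2^{-j}|I|)$. This proves the claim.

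Carleson's embedding theorem now gives the case $p=2$. The $\lambda_l$ are lacunary, and $|\partial_xW_l|\le\lambda_l$ by Bernstein's inequality. So the $\ell^2$-valued kernel $(W_l(x,y)\lambda_l\check\chi(\lambda_l(x-x')))_l$ is $O(|x-x'|^{-1})$, with gradient $O(|x-x'|^{-2})$. We apply the Hilbert space valued Calder\'on-Zygmund theorem \cite[Ch.~II]{St} to the direct sum over $\alpha$, and integrate in $y$.
\end{proof}

\subsection{The upper bound}
We first show that the unmixed paraproduct is small. Let
$$
\PP f=\Big(\sum_{k<l}\omega_{kl}^2W_k^2W_l^2|E_{l'}^1E_{k'}^2f|^2\Big)^{1/2}.
$$

\begin{lemma}\label{small}
For gapped $f\in H^p$, we have $\|\PP f\|_p\lesssim_p(L^{-\eta}+2^Lh_0^{-\eta})\|f\|_p$.
\end{lemma}

\begin{proof}
If $k<l$, the path to $l$ precedes $k'$ in the enumeration $s_2$. So, for gapped $F$,
$$
W_kW_lE_{l'}^1E_{k'}^2F=W_k\tilde E_{k'}^2(W_l\tilde E_{l'}^1F).
$$
Let $u$ run over the vertices of height $h$, and let $F_u$ be gapped. Two applications of Lemma \ref{oneparam} give
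\begin{equation}\label{twice}
\Big\|\Big(\sum_u\sum_{\substack{k<l\\ \text{below }u}}|W_kW_lE_{l'}^1E_{k'}^2F_u|^2\Big)^{1/2}\Big\|_p\lesssim_ph\Big\|\Big(\sum_u|F_u|^2\Big)^{1/2}\Big\|_p.
\end{equation}
Taking $h=n$, we obtain the crude bound $\|\PP f\|_p\lesssim_p2^L\|f\|_p$.

For a pair of level $t$, let $u$ be its common ancestor of height $h_t$, and write
$$
E_{l'}^1E_{k'}^2f=E_{l'}^1E_{k'}^2\Delta_u^1\Delta_u^2f+\big(E_uf+E_{l'}^1\Delta_u^1E_u^2f+E_u^1E_{k'}^2\Delta_u^2f\big).
$$
Let $\PP'f$ and $\PP''f$ be the square functions formed, like $\PP f$, with the first term and with the bracket. By \eqref{twice}, each level contributes $O(L^{-1}\|f\|_p)$ to $\PP'f$. The levels are summed in $\ell^2$, so
$$
\|\PP'f\|_p\lesssim_pL^{-1+1/\min(p,2)}\|f\|_p.
$$
In particular, $\|\PP''f\|_p\lesssim_p2^L\|f\|_p$ for all $1<p<\infty$.

Each of the three functions $F$ in the bracket has spectrum in $0\le\xi_\nu\le\tau_{s_\nu(u)}$ for some $\nu$. If $h(k,l)=h$, the paths to $k$ and $l$ together contain $h_t+h$ vertices strictly below $u$. So (R1) gives $\|W_kW_lF\|_2^2\le2^{-h_t-h}\|W_uF\|_2^2$. There are $2^{h_t+h}/4$ such pairs below $u$. Summing over $h\le h_t$ and using Lemma \ref{tree},
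\begin{align*}
\|\PP''f\|_2^2&\lesssim\sum_t\frac{h_t}{(Lh_t)^2}\sum_{|u|=n-h_t}\big(\|W_uE_uf\|_2^2+\|\Delta_u^1f\|_2^2+\|\Delta_u^2f\|_2^2\big)\\
&\lesssim h_0^{-1}\|f\|_2^2.
\end{align*}
The projection onto gapped functions is bounded on each $L^p$, uniformly in the parameters. So we can interpolate, and get $\|\PP''f\|_p\lesssim_p2^Lh_0^{-\eta}\|f\|_p$.
\end{proof}

\begin{proof}[Proof of \eqref{upper}]
The spectrum of $B_{kl}$ lies in
$$
[Q^{s_1(l')},\tau_{s_1(l')}]\times[Q^{s_2(k')},\tau_{s_2(k')}].
$$
Since $f$ and $g$ have non-negative frequencies, we may apply $E=E_{l'}^1E_{k'}^2$ to both in $\int fg\overline{B_{kl}}$. Expand $E=(E_l^1+D_{l'}^1)(E_k^2+D_{k'}^2)$. A term contributes only if it contains both $D_{l'}^1$ and $D_{k'}^2$. So, with $D=D_{l'}^1D_{k'}^2$, we may replace $fg$ by
\begin{multline*}
(D_{l'}^1E_k^2f)(E_l^1D_{k'}^2g)+(E_l^1D_{k'}^2f)(D_{l'}^1E_k^2g)\\
+(Ef)(Dg)+(Df)(Eg)-(Df)(Dg).
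\end{multline*}
We have $|B_{kl}|\le N^2\|A\|\omega_{kl}W_kW_l$ and $\omega_{kl}\le1/h_0$. By Cauchy-Schwarz, Lemma \ref{small} and the Littlewood-Paley inequality, the last three terms contribute $O(N^2\|A\|(L^{-\eta}+2^Lh_0^{-\eta}))$ in total.

The first two terms are symmetric, so we treat the first. Let $f_{l,i}$ be the part of $f$ with $\xi_1$ within a factor $2$ of $8^iQ^{s_1(l')}$. Let $g_{k,j}$ be the part of $g$ with $\xi_2$ within a factor $2$ of $8^{N+j}Q^{s_2(k')}$. Only these parts interact with the $(i,j)$ term of $B_{kl}$. The contribution of the pair $(k,l)$ is therefore
$$
\omega_{kl}\int\sum_{i,j}\overline{A_{ij}}\,\big(\overline{\zeta_{l,i}}\,W_kE_k^2f_{l,i}\big)\big(\overline{\zeta_{k,N+j}}\,W_lE_l^1g_{k,j}\big).
$$
We bound the integrand pointwise using the operator norm of $A$. The pairs of level $t$ then contribute at most
$$
\frac{\|A\|}{Lh_t}\Big\|\Big(\sum_{l,i}\sum_k|W_kE_k^2f_{l,i}|^2\Big)^{1/2}\Big\|_p\Big\|\Big(\sum_{k,j}\sum_l|W_lE_l^1g_{k,j}|^2\Big)^{1/2}\Big\|_{p'},
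$$
where $k$ and $l$ lie below the same vertex of height $h_t$. Both norms are $O(h_t^{1/2})$, by Lemma \ref{oneparam} and the Littlewood-Paley inequality. The sum over the $L$ levels is $O(\|A\|)$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Proposition \ref{block}]
Choose $L,h_0,K$ so that the large bracket in \eqref{upper} is at most $2$ for $p=2,3,\dots,N+1$. For a fixed integer $p\ge2$ this omits only finitely many $N$. By symmetry and interpolation, the form in \eqref{upper} is then $O_p(\|A\|)$ for every $1<p<\infty$, uniformly in $N$.

Let $e_i=\sum_kW_k\zeta_{k,i}$ for $1\le i\le2N$. These functions and $B_A$ are trigonometric polynomials with frequencies in $[1,\infty)^2$. Let $\mathbb E$ be the mean over a period. A sum $\sum_sa_sQ^s$ with integers $|a_s|<Q/2$ vanishes only if every $a_s$ does. So, in the following means, different vertices behave as independent variables. We find that $\mathbb E\,e_i\overline{e_j}=(2m_2)^n\delta_{ij}$ and
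$$
\mathbb E\,e_ie_{N+j}\overline{B_A}=\gamma\overline{A_{ij}},\qquad\gamma=\sum_{k<l}\omega_{kl}\,\mathbb E\,W_k^2W_l^2.
$$
There are $2^{n+h}/4$ pairs with $h(k,l)=h$, and each has $\mathbb E\,W_k^2W_l^2\ge m_4^{n+h}\ge2^{-n-h-1}$. Hence
$$
\gamma\ge\frac18\sum_{t=1}^L\frac{h_t-h_{t-1}}{Lh_t}=\frac1{16}.
$$

Fix a non-zero $\vartheta\in\Sc_+$ with spectrum in $(0,1/10)^2$. Put $b_A=\overline\vartheta^2B_A$, $f_i=\overline\vartheta e_i$ and $g_j=\overline\vartheta e_{N+j}$. All these functions belong to $\Sc_+$. Since $\Gamma_{b_A}(f,g)=\int(\vartheta f)(\vartheta g)\overline{B_A}$, we have $\|C_{b_A}\|_{p\to p}\lesssim_p\|A\|$. The functions $|\vartheta|^2$ and $|\vartheta|^4$ have spectrum in $(-1,1)^2$. So $(f_i)$ and $(g_j)$ are orthogonal systems whose members have a common norm, at most $\|\vartheta\|_2$, and
$$
\Gamma_{b_A}(f_i,g_j)=\gamma\|\vartheta\|_4^4\,\overline{A_{ij}}.
$$
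It remains to normalize $f_i,g_j$ and to multiply $b_A$ by a bounded constant.

Finally, each point of the spectrum of $b_{ij}$ is within ten percent, in each coordinate, of some point $(8^iQ^{s_1(l')},8^{N+j}Q^{s_2(k')})$. This gives the separation of the spectra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matrices}]
Proposition \ref{block} is invariant under translations and dilations, when we normalize symbols in $L^\infty$ and test functions in $L^2$. We dilate the $N$-th block so that $\sum_{i,j}\|b_{ij}^N\|_2\le2^{-N}$, and so that all frequencies $\xi_1$ of $b_{ij}^N,f_i^N,g_j^N$ exceed ten times those of the earlier blocks. Then each $\psi_R$ meets the spectrum of at most one $b_{ij}^N$. Moreover, the full systems $(f_i^N)$ and $(g_j^N)$ are orthonormal, and
\begin{equation}\label{recover}
\Gamma_b(f_i^N,g_j^N)=\overline{A_{ij}^N}.
\end{equation}
Hence $\sup\|A^N\|\lesssim\|C_b\|_{2\to2}\le\|C_b\|_{p\to p}$, and compactness of $C_b$ forces $\|A^N\|\to0$.

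A bi-commutator with Schwartz symbol is compact on every $L^p$. Indeed, for a tensor product of Schwartz functions it is Hilbert-Schmidt on $L^2$, and sums of such products approximate the symbol uniformly. We can therefore translate the blocks, which does not affect the previous paragraph, so that for some pairwise disjoint discs $O_N$
$$
\sum_{i,j}\|C_{b_{ij}^N}-1_{O_N}C_{b_{ij}^N}1_{O_N}\|_{p\to p}\le2^{-N},\qquad1+\tfrac1N\le p\le N+1.
$$
Let $b^N=\sum_{i,j}A^N_{ij}b^N_{ij}$. Then $C_b$ is the $\ell^p$ direct sum of the compact operators $1_{O_N}C_{b^N}1_{O_N}$, of norms $O_p(\|A^N\|)$, plus a series of compact operators whose norms sum to $O_p(\sup\|A^N\|)$. This proves the upper bound, and compactness when $\|A^N\|\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nogo}]
(a) Apply Theorem \ref{matrices} to $A^N_{jk}=N^{-3/4}e^{2\pi ijk/N}$ and to $\tilde A^N_{jk}=N^{-3/4}$. The entries have the same moduli, while $\|A^N\|=N^{-1/4}$ and $\|\tilde A^N\|=N^{1/4}$.

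(b) The maps $A\mapsto b_A$ and $b\mapsto(\overline{\Gamma_b(f_i,g_j)})_{i,j}$ factor the identity of the $N\times N$ matrices through either space, with norms bounded independently of $N$. By the theorem of Gordon and Lewis \cite{GL}, the least constant with which this identity factors through a Banach lattice tends to infinity with $N$.
\end{proof}

\end{document}
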